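\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb,mathrsfs,amscd,enumerate}
\usepackage{hyperref}

\newcommand{\ra}{\rightarrow}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\NN}{{\mathbb N}}
\newcommand{\SA}{{\mathscr A}}
\newcommand{\SAal}{{\mathscr A}_{a\ell}}
\newcommand{\fD}{{\mathfrak D}}
\newcommand{\fB}{{\mathfrak B}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\Ad}{{\rm Ad}}
\newcommand{\diam}{{\rm diam}}
\newcommand{\tr}{{\rm tr}}

\title{Witten's anomaly and gaplessness in quantum lattice systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
\noindent
We construct an action of $SU(2)$ which carries Witten's global anomaly on a 3d lattice with four fermionic modes per site. The group law holds exactly, and the charges are quadratic with exponentially decaying coefficients. The action commutes with a Hamiltonian whose only gapless excitation is one Weyl doublet. We prove that no Hamiltonian with rapidly decaying interactions which commutes with this action has a gapped ground state. The proof allows interactions of any strength and ancillas with on-site symmetry. It assumes neither translation invariance nor a field-theoretic description, so it also excludes topological and fracton order. The anomaly is extracted by localizing the symmetry successively to a plane, a line and a point, where what remains is an automorphism implemented by a fermionic operator. The same results hold for every quaternionic representation of a compact connected Lie group with odd instanton index.
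\end{abstract}
\pagebreak
\tableofcontents

\section{Introduction}

An 't Hooft anomaly is a property of the way a symmetry acts, yet it restricts the ground states of every Hamiltonian with that symmetry. In more than one spatial dimension the restriction is often mild: a trivial gapped ground state is forbidden, but a topologically ordered one is allowed. Some anomalies are believed to forbid a gap altogether, a phenomenon known as symmetry-enforced gaplessness \cite{WangSenthil}. The basic non-perturbative example is Witten's anomaly \cite{Witten}. For one Weyl fermion in the doublet of $SU(2)$ an instanton has a single zero mode, so a gauge transformation of winding number one changes the fermion parity \cite{WWW}. No Topological Quantum Field Theory (TQFT) can carry this anomaly \cite{GHOTY,CO}.

For quantum lattice systems this raises two questions. The first is whether the anomaly can occur at all when every site has a finite-dimensional Hilbert space. For perturbative anomalies there are no-go theorems \cite{NN,FX,KSchain}. Witten's anomaly is visible in Euclidean lattice theories \cite{Neuberger,BarCampos}, but these do not provide a group action on a lattice algebra of observables. The closest Hamiltonian result we know of is due to Gioia and Thorngren \cite{GT}. They found a Weyl doublet with two exact $U(1)$ charges which generate $SU(2)$ at low energies, while on the lattice they generate the infinite-dimensional Onsager algebra; see also \cite{LPS}. Among free-fermion symmetries, those commuting with a single-particle Hamiltonian were recently found to be stably compatible with an atomic insulator, even when they are not on-site \cite{Free}.

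The second question is whether the anomaly forbids a gap on the lattice. The TQFT argument does not decide this, since a gapped 3d system need not be described by a TQFT, as fracton models show. Lattice anomaly indices in more than one dimension are typically used to exclude short-range entangled or invertible states \cite{KX,CK}, which is a much weaker conclusion.

As far as we know both questions have been open, and in this paper we answer both affirmatively. Let $G$ be a compact connected Lie group and let $\pi:G\ra Sp(n)$ be a quaternionic representation. We say that $\pi$ has odd instanton index if the image of $\pi_3(G)\ra\pi_3(Sp(n))=\ZZ$ contains an odd integer. The main example is $G=SU(2)=Sp(1)$. More generally, the representation of $SU(2)$ with half-integer isospin $j$ has index $\frac23 j(j+1)(2j+1)$, which is odd exactly when $j\in 2\ZZ+\frac12$. This is Witten's condition.

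{\it For every $\pi$ with odd instanton index we construct an action of $G$ on the lattice $\ZZ^3$ with $4n$ fermionic modes per site, generated by charges with exponential tails, which has the following properties.
\begin{enumerate}[(1)]
\item It commutes with a Hamiltonian whose only gapless excitation is one Weyl fermion in the representation $\pi$.
\item No Hamiltonian which commutes with it, and whose interactions are uniformly bounded and decay faster than any power of the distance, has a gapped ground state. This remains true after adding finite-dimensional ancillas on which $G$ acts on-site.
\item Two copies of it commute with an on-site Hamiltonian which has a gapped ground state.
\end{enumerate}}
\noindent
Here the gap refers to a single ground state of the infinite system in its own GNS representation. Thus (2) also excludes states with topological order, fracton order, or spontaneously broken discrete symmetries.

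The method comes from the work of Kapustin and Xu \cite{KX}. They observe that automorphisms localized on half-planes, half-lines and points form a higher group, because the commutator of two localized automorphisms is localized on the intersection of the two regions. The anomaly of a discrete group is what remains after its action has been truncated down to a point. If the group preserves a short-range entangled state, all truncations can be chosen to preserve it, and the anomaly vanishes. For a general gapped state this last step fails, since a truncation may leave behind a domain wall or an anyon.

We apply the same procedure to a three-sphere in a Lie group, rather than to tuples of group elements. Each truncation lowers by one both the dimension of the sphere and the dimension of the region where it acts. Every automorphism which has to be truncated is then connected to the identity, so it is enough to truncate generators. A spectral gap alone allows one to do this without disturbing the state, and this is why topological order does not help.

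Several other ingredients are borrowed. The calculus of localized derivations and the state-preserving decomposition of generators are due to Kapustin and Sopenko \cite{KS} and Artymowicz, Kapustin and Yang \cite{AKY}, following Hastings \cite{Hastings}. Trading a dimension of space for a dimension of a sphere is familiar from higher Berry classes \cite{KapSpo} and parity pumps \cite{TeoKane}. Dressing a charge with a spectral projection of the Wilson--Dirac operator is the idea behind Ginsparg--Wilson symmetries \cite{Luscher,CHN}. The Weyl nodes of our Hamiltonian are an instance of the nodes of a projected spin operator in a topological insulator \cite{Lin}.

Section 2 collects the facts about localized derivations that we need. Section 3 constructs a boundary map for spheres of automorphisms, and Section 4 uses it to define the anomaly. In Section 5 we build the lattice action, prove (1) and (3), and compute its anomaly. Statement (2) is proved in Section 6. Some single-particle computations are left to the Appendix.

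\section{Localized derivations and automorphisms}

Each site of $\ZZ^3$ carries a $\ZZ_2$-graded Hilbert space, and the dimensions of these spaces are bounded. Let $\SA$ be the graded quasi-local $C^*$-algebra and $\Theta$ its fermion parity automorphism. Let $\SAal\subset\SA$ be the Fr\'echet algebra of almost local observables, i.e.\ those which can be approximated on a ball of radius $r$ with an error $O(r^{-\infty})$. All states are assumed to be even, $\psi\circ\Theta=\psi$. Distances are measured in the $\ell^\infty$ metric.

A brick is a product of three finite integer intervals. The derivations we consider have the form
$$
F(a)=\sum_Y [F^Y,a].
$$
Here $Y$ runs over bricks, and $F^Y$ is even, anti-Hermitian, traceless, supported on $Y$, and has vanishing partial trace onto every smaller brick. The terms $F^Y$ are determined by $F$. For $U\subset\RR^3$ let $\fD(U)$ be the Fr\'echet space of derivations for which all the norms
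$$
\|F\|_{U,m}=\sup_Y\,\bigl(1+\diam\, Y+d(Y,U)\bigr)^m\,\|F^Y\|,\qquad m=0,1,2,\ldots,
$$
are finite. We write $\fD=\fD(\RR^3)$. By a Hamiltonian we mean an element $H\in\fD$, to be thought of as $i$ times the commutator with the energy. For an automorphism $\alpha$ we write ${}^\alpha\!F=\alpha F\alpha^{-1}$.

We only need sets $U,V$ obtained by imposing on each coordinate either no condition or one of $x_i\geq0$, $x_i\leq 0$, $x_i=0$. For these the following facts hold.
\begin{enumerate}[(A)]
\item $\fD(U\cap V)=\fD(U)\cap\fD(V)$ as Fr\'echet spaces, and the commutator is a continuous map $\fD(U)\times\fD(V)\ra\fD(U\cap V)$.
\item For $F\in\fD(\{0\})$ the sum $\sum_Y F^Y$ converges in norm, and depends continuously on $F$.
\item Let $F(p,t)\in\fD$ be smooth in $t$ and in some parameters $p$. The equation $\partial_t\alpha=\alpha\circ F$ on $\SAal$, with $\alpha(p,0)=1$, has a unique solution by automorphisms commuting with $\Theta$. They are called locally generated, and they form a smooth family in the sense defined below. Conjugation by $\alpha(p,t)^{\pm1}$ takes smooth $\fD(U)$-valued functions of $(p,t)$ to smooth $\fD(U)$-valued functions.
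\item Let $H\in\fD$ and $\tau_t=e^{tH}$. For every $m$ there are $C,m'$ such that $\|{}^{\tau_t}\!F\|_{U,m}\leq C(1+|t|)^{m'}\|F\|_{U,m'}$. Likewise, for $a\in\SAal$ each seminorm of $\tau_t(a)$ grows at most polynomially in $t$.
\end{enumerate}
See \cite[Section 2 and Appendix A]{AKY}, which treats graded systems. For the dependence on time and parameters in (C) see \cite[Appendix E]{KS} and \cite[Section 2.2]{AKS}. The last two references are written for spin systems. Their inputs are Duhamel's formula and Lieb--Robinson bounds, which hold equally for even fermionic interactions \cite{NSY}.

A family $\alpha(p)$ of locally generated automorphisms is smooth if $\alpha(p)(a)$ is a smooth $\SAal$-valued function for each $a\in\SAal$, and $d\alpha=\alpha\circ\theta$ for a smooth $\fD$-valued 1-form $\theta=\alpha^{-1}d\alpha$. This form is flat:
\begin{equation}\label{eq:flat}
\partial_\nu\theta_\mu-\partial_\mu\theta_\nu+[\theta_\nu,\theta_\mu]=0.
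\end{equation}
By an action of $G$ we mean a homomorphism $\rho$ from $G$ to locally generated automorphisms which is a smooth family. It is on-site if it comes from even unitary representations on the individual sites, with uniformly bounded generators.

A state $\psi$ is a gapped ground state of $H\in\fD$ if there is $\Delta>0$ such that
\begin{equation}\label{eq:gap}
-i\psi\bigl(a^*H(a)\bigr)\geq\Delta\bigl(\psi(a^*a)-|\psi(a)|^2\bigr)
\end{equation}
for all local, and hence all almost local, $a$. Then $\psi$ is invariant under $\tau_t=e^{tH}$. The generator $\hat H$ of $\tau_t$ in the GNS representation annihilates the cyclic vector $\Omega$ and is at least $\Delta$ on its orthogonal complement. Such a state is pure, because $e^{it\hat H}$ belongs to the weak closure of $\SA$ \cite[Proposition 5.3.19]{BR}.

We say that $F\in\fD$ preserves $\psi$ if $\psi\circ F=0$ on $\SAal$. Such derivations form a closed Lie subalgebra. If all members of a smooth family preserve $\psi$, then so does $\theta$. Conversely, if $F(p,t)$ in (C) preserves $\psi$, then so does $\alpha(p,t)$, since $\partial_t(\psi\circ\alpha^{-1})=-\psi\circ F\circ\alpha^{-1}=0$.

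\section{The boundary map}

Let $Z_k\subset\RR^3$ be the span of the first $k$ coordinate axes, so that $Z_3=\RR^3$ and $Z_0=\{0\}$. For $k\geq1$ let $\Pi_k^\pm=\{\pm x_k\geq0\}$ and $Z_k^\pm=Z_k\cap\Pi_k^\pm$. By (A) we have a square of inclusions of ideals
$$
\begin{CD}
\fD(Z_{k-1}) @>>> \fD(Z_k^+)\\
@VVV @VVV\\
\fD(Z_k^-) @>>> \fD(Z_k)
\end{CD}
$$
in which the commutator of the two off-diagonal corners lies in the upper left one. This is the Lie algebra counterpart of the crossed square in \cite{KX}.

A truncation is a continuous linear map $\sigma:\fD(Z_k)\ra\fD(Z_k^+)$ such that $1-\sigma$ is a continuous map to $\fD(Z_k^-)$. Truncations form a convex set. The standard truncation $\sigma_k$ keeps the terms $F^Y$ with $Y\subset\Pi_k^+$ and discards the others. Indeed, if $U$ imposes no condition on $x_k$, then $d(Y,U\cap\Pi_k^+)=d(Y,U)$ for the bricks which are kept and $d(Y,U\cap\Pi_k^-)=d(Y,U)$ for the others. Hence we have continuous maps
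\begin{equation}\label{eq:standard}
\sigma_k:\fD(U)\ra\fD(U\cap\Pi_k^+),\qquad 1-\sigma_k:\fD(U)\ra\fD(U\cap\Pi_k^-).
\end{equation}

Let $I=[0,1]$. By a $k$-sphere we mean a smooth family $\alpha$ over $I^k$ which equals $1$ near the boundary of $I^k$, and whose form $\theta$ is smooth with values in $\fD(Z_k)$. A homotopy of $k$-spheres is a smooth family over $I^k\times I$ which equals $1$ near $(\partial I^k)\times I$, and whose form, including its component along the last factor, is smooth with values in $\fD(Z_k)$. A $0$-sphere is simply a locally generated automorphism.

Let $\alpha$ be a $k$-sphere with $k\geq1$, and write the coordinates on $I^k$ as $(p,t)$ with $p\in I^{k-1}$. Choose a truncation $\sigma$, set $\theta_t^+=\sigma(\theta_t)$ and $\theta_t^-=\theta_t-\theta_t^+$, and solve
\begin{equation}\label{eq:boundary}
\partial_t\alpha^+=\alpha^+\circ\theta_t^+,\qquad \alpha^+(p,0)=1.
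\end{equation}
We define the boundary of $\alpha$ by $(\partial\alpha)(p)=\alpha^+(p,1)$. The same definition applies to a homotopy. In that case $p$ includes the homotopy parameter $s$, and we allow the truncation to depend on it as $(1-s)\sigma'+s\sigma''$.

{\it The boundary of a $k$-sphere is a $(k-1)$-sphere, and the boundary of a homotopy of $k$-spheres is a homotopy of $(k-1)$-spheres.}

We prove both statements together. Near the boundary of $I^{k-1}$ we have $\theta_t=0$, and therefore $\alpha^+=1$. It remains to check the localization of the form $\theta^+=(\alpha^+)^{-1}d\alpha^+$ at $t=1$. Suppose that a smooth $\fD$-valued function $X$ satisfies
\begin{equation}\label{eq:ode}
\partial_tX+[\theta_t^+,X]=S,\qquad X(p,0)=0.
\end{equation}
Then $\partial_t({}^{\alpha^+}\!X)={}^{\alpha^+}\!S$, so
$$
{}^{\alpha^+(p,t)}\!X(p,t)=\int_0^t{}^{\alpha^+(p,r)}\!S(p,r)\,dr .
$$
By (C), if $S$ is smooth with values in $\fD(U)$, then so is $X$.

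Let $\mu$ label the coordinates $p$. By flatness of $\theta^+$, the function $X=\theta_\mu^+$ satisfies (\ref{eq:ode}) with $S=\partial_\mu\theta_t^+$. Hence it is smooth with values in $\fD(Z_k^+)$. Subtracting this equation from the flatness equation (\ref{eq:flat}) for $\theta$, we find that $X=\theta_\mu-\theta_\mu^+$ satisfies (\ref{eq:ode}) with
$$
S=\partial_\mu\theta_t^--[\theta_t^-,\theta_\mu].
$$
By (A) this is smooth with values in $\fD(Z_k^-)$, and hence so is $\theta_\mu-\theta_\mu^+$. At $t=1$ we have $\alpha=1$ for all $p$, so $\theta_\mu=0$. Therefore $\theta_\mu^+(p,1)$ is smooth with values in $\fD(Z_k^+)\cap\fD(Z_k^-)=\fD(Z_{k-1})$, as claimed.

\section{An anomaly in three dimensions}

We call an automorphism of $\SA$ bosonic if it equals $\Ad_u$ for an even unitary $u\in\SA$, and fermionic if it equals $\Ad_u\circ\Theta$ for an odd unitary $u\in\SA$. The factor $\Theta$ ensures that a fermionic automorphism acts trivially on observables, even or odd, which are supported away from $u$. The product of a fermionic and a bosonic automorphism is fermionic.

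Homotopic $0$-spheres differ by a bosonic automorphism. Indeed, by (B) a homotopy $\beta_s$ satisfies $\partial_s\beta_s=\beta_s\circ[b_s,\cdot\,]$, where $b_s\in\SA$ is even, anti-Hermitian and norm-continuous in $s$. The solution of $\partial_sv_s=v_sb_s$ with $v_0=1$ is an even unitary, and $\beta_s=\beta_0\circ\Ad_{v_s}$.

Now let $\rho$ be an action of $G$, and let $\gamma:I^3\ra G$ be a smooth map which equals $1$ near the boundary. Then $\rho\circ\gamma$ is a $3$-sphere, and we can form the automorphism
\begin{equation}\label{eq:anomaly}
\beta=\partial\,\partial\,\partial\,(\rho\circ\gamma).
\end{equation}
Any two choices of the three truncations are joined by a linear interpolation. By Section 3 the resulting $0$-spheres are homotopic, and the same is true if $\gamma$ is changed by a homotopy. Thus, up to a bosonic automorphism, $\beta$ depends only on $\rho$ and on the class of $\gamma$ in $\pi_3(G)$.

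We say that $\rho$ {\it has the Witten anomaly} if $\beta$ is fermionic for some $\gamma$. By what we have just shown, this can be tested with any truncations. One may think of $\beta$ as a gauge transformation with winding $\gamma$ concentrated near the origin, so the definition is a lattice version of the statement that such a transformation changes the fermion parity.

The Witten anomaly survives the addition of ancillas with an on-site action $\rho_0$. To see this, use the standard truncations. The generators of $\rho\otimes\rho_0$ are sums of two commuting parts which are truncated separately, so the boundary of the product is the product of the boundaries. For $\rho_0\circ\gamma$ the solution of (\ref{eq:boundary}) is the same on-site transformation restricted to $\Pi_3^+$, and it equals $1$ at $t=1$. Thus $\beta$ is replaced with $\beta\otimes1$. If $\beta=\Ad_u\circ\Theta$ with $u$ odd, then $\beta\otimes1$ is given by the same formula, where $\Theta$ is now the parity of the combined system.

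\section{A lattice Weyl fermion}

\subsection{The symmetry}

Let $\HH$ be the quaternions, and consider the real Hilbert space
$$
\cE=\ell^2(\ZZ^3;\,\HH^n\otimes\RR^2).
$$
The algebra $\SA$ is generated by Majorana operators $c(f)=c(f)^*$, $f\in\cE$, with $\{c(f),c(f')\}=2\langle f,f'\rangle$. There are $8n$ of them per site, which is $4n$ fermionic modes. An orthogonal operator $O$ on $\cE$ defines an automorphism $\alpha_O:c(f)\mapsto c(Of)$. An antisymmetric operator $K$ defines a derivation
$$
F_K=\tfrac14\sum_{a,b}K_{ab}\,[c_ac_b,\cdot\,],\qquad F_K(c(f))=c(Kf),
$$
where $a,b$ label an on-site orthonormal basis.

Let $\fB(U)$ be the space of operators whose matrix elements between the sites $x$ and $y$ are $O\bigl((1+|x-y|+d(x,U))^{-m}\bigr)$ for every $m$. The term $F_K^Y$ consists of the boundedly many monomials whose two sites are opposite corners of $Y$. It follows that $F_K\in\fD(U)$ if and only if $K\in\fB(U)$, with equivalent topologies, and that
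\begin{equation}\label{eq:compress}
\sigma_k(F_K)=F_{\chi_kK\chi_k},
\end{equation}
where $\chi_k$ is the projection onto the sites in $\Pi_k^+$. If $K(t)$ is a smooth path in $\fB(\RR^3)$, the flow of $F_{K(t)}$ is $\alpha_{O(t)}$, where $\partial_tO=OK$.

Let $R_1,R_2,R_3$ be right multiplication by the imaginary units on $\HH^n$. These operators are antisymmetric, anticommute with each other, square to $-1$, and commute with the left action of $Sp(n)$. Let $\kappa_1,\kappa_3$ be the two real Pauli matrices acting on $\RR^2$, and let $T_\mu$ be the lattice translations. We set
$$
S_\mu=\tfrac12(T_\mu-T_\mu^{-1}),\qquad M=2-\tfrac12\sum_{\mu=1}^3(T_\mu+T_\mu^{-1}),
$$
and define the Wilson--Dirac operator and its negative spectral projection:
\begin{equation}\label{eq:D}
D=\sum_{\mu=1}^3S_\mu R_\mu\kappa_1+M\kappa_3,\qquad P=\tfrac12\bigl(1-D|D|^{-1}\bigr).
\end{equation}
The operator $D$ is symmetric and $D^2\geq1$ (see the Appendix). Hence $P$ is real-analytic in the momentum, and its matrix elements decay exponentially. Since $P$ commutes with $Sp(n)$, the formula
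\begin{equation}\label{eq:U}
U(g)=\pi(g)P+1-P
\end{equation}
defines an orthogonal representation of $G$. Our symmetry is
$$
\rho_\pi(g)=\alpha_{U(g)}.
$$
Its generators are $F_{\pi(\xi)P}$, where $\xi$ is in the Lie algebra of $G$. They have exponential tails, so $\rho_\pi$ is an action in the sense of Section 2.

\subsection{Symmetric Hamiltonians}

Let $D_\perp=D-S_3R_3\kappa_1$ and $B=R_3\kappa_3D_\perp$, and let $L$ be left multiplication by a fixed imaginary unit on $\HH^n$. We check in the Appendix that $B$ is antisymmetric and commutes with $D$ and with $Sp(n)$. Therefore
$$
h=BP+L(1-P)
$$
is antisymmetric and commutes with $U(g)$, and $F_h$ is a Hamiltonian commuting with $\rho_\pi$.

On the range of $1-P$ the one-particle energies are $\pm1$. At momentum $q$, the complexified range of $P$ is $\CC^{2n}\otimes\CC^2$. The group acts on the first factor through $\pi$, and $ih$ acts on the second factor as a traceless Hermitian matrix with eigenvalues $\pm E(q)$, where
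\begin{equation}\label{eq:E}
E(q)^2=\sin^2q_1+\sin^2q_2+(2-\cos q_1-\cos q_2-\cos q_3)^2 .
\end{equation}
This vanishes only at $\pm q_*$, where $q_*=(0,0,\pi/2)$. Near $q_*$ we have $E^2=|q-q_*|^2+O(|q-q_*|^3)$. In a smooth frame the matrix is a combination of the three Pauli matrices, and its vector of coefficients has length $E$. The derivative of this vector at $q_*$ is therefore an orthogonal matrix, so $q_*$ is a Weyl point. The modes near $-q_*$ are the adjoints of the modes near $q_*$. Thus there is exactly one Weyl fermion, and it transforms in the representation $\pi$. This proves (1).

For two copies, the operator $(f,f')\mapsto(-f',f)$ on $\cE\oplus\cE$ is antisymmetric, squares to $-1$ and commutes with $U(g)\oplus U(g)$. It defines a symmetric on-site Hamiltonian with a gapped product ground state. This proves (3).

\subsection{The anomaly}

We now show that {\it if $\pi$ has odd instanton index, then $\rho_\pi$ has the Witten anomaly.} We will identify the boundary maps of Section 3 with connecting maps in the K-theory of real $C^*$-algebras.

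For a real $C^*$-algebra $\mathcal B$, the group $KO_{m+1}(\mathcal B)$ is the $m$-th homotopy group of the group of unitary matrices, of arbitrarily large size, which differ from $1$ by a matrix over $\mathcal B$. Let $\cC_k$ be the real $C^*$-algebra generated by $T_1,\ldots,T_k$. Let $\cK$ and $\cT$ be the algebras of compact and of Toeplitz operators on the real space $\ell^2(\NN)$. We use three standard facts \cite{Schroder}.
\begin{enumerate}[(K1)]
\item $KO_1(\cK)=\ZZ_2$. The class of an orthogonal operator $O\in1+\cK$ is the parity of $\dim\ker(O+1)$.
\item The Toeplitz extension $0\ra\mathcal B\otimes\cK\ra\mathcal B\otimes\cT\ra\mathcal B\otimes\cC_1\ra0$ has a connecting map
$$
\delta:KO_{m+1}(\mathcal B\otimes\cC_1)\ra KO_m(\mathcal B\otimes\cK),
$$
which is natural in $\mathcal B$ and whose kernel is the image of $KO_{m+1}(\mathcal B)$. For $m\geq1$ it is computed as follows. Take a family of unitaries on $I^m$ which equals $1$ on the boundary, lift it to $\mathcal B\otimes\cT$ so that the lift equals $1$ on all faces except $t=1$, and restrict to $t=1$.
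\item (Bott periodicity.) Let $\mathcal B$ be unital. Regard a projection $Q$ over $\mathcal B\otimes\HH$ as a matrix over $\mathcal B$, with the quaternions acting on $\HH=\RR^4$ from the right. Assign to it the map $Sp(1)\ni g\mapsto gQ+1-Q$, with $g$ acting from the left. This defines a natural isomorphism $b:KO_0(\mathcal B\otimes\HH)\ra KO_4(\mathcal B)$.
\end{enumerate}

Choose $\gamma$ so that $\pi\circ\gamma$ has odd degree $N$, and use the standard truncations. We claim that for $k=3,2,1,0$ the $k$-sphere obtained from $\rho_\pi\circ\gamma$ is $\alpha_{O_k}$, where $O_k$ is norm-smooth and $O_k-1$ is a matrix over $\cC_k\otimes\cK^{\otimes(3-k)}$. This algebra acts on the sites $\ZZ^k\times\NN^{3-k}$, and by zero on the others. For $k=3$ we have $O_3=U\circ\gamma$. Given $O_k$, put $K=O_k^{-1}\partial_tO_k$. By (\ref{eq:compress}) the solution of (\ref{eq:boundary}) is $\alpha_{O^+}$, where
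\begin{equation}\label{eq:lift}
\partial_tO^+=O^+\chi_kK\chi_k,\qquad O^+(p,0)=1 .
\end{equation}
The compression $\chi_kK\chi_k$ is a Toeplitz operator in the $k$-th coordinate with symbol $K$. Thus $O^+$ is a norm-smooth lift of $O_k$ of the kind described in (K2). Setting $O_{k-1}(p)=O^+(p,1)$ proves the claim, and also shows that
$$
[O_0]=\delta^3[O_3]\in KO_1(\cK^{\otimes3})=\ZZ_2 .
$$

Let $P_1$ be the projection (\ref{eq:D}) for $n=1$. It is a $2\times2$ matrix over $\cC_3\otimes\HH$. The group $\pi_3(Sp(n))$ is generated by the inclusion of $Sp(1)$, so (\ref{eq:U}) gives $[O_3]=N\,b[P_1]$. Let $P_0=\frac12(1-\kappa_3)$ and
$$
z=b\bigl([P_1]-[P_0]\bigr)\in KO_4(\cC_3).
$$
Since $P_0$ contains no translations, $\delta\, b[P_0]=0$. Therefore $[O_0]=N\delta^3z$, and we have to show that $\delta^3z\neq0$.

First, $z\neq0$. Projections over $\cC_3\otimes\HH$ are band projections with a time reversal symmetry which squares to $-1$. The strong invariant of Fu, Kane and Mele \cite{FKM} is a homotopy invariant of such projections which is multiplicative under direct sums, so it defines a homomorphism $KO_0(\cC_3\otimes\HH)\ra\{\pm1\}$. In the presence of an inversion symmetry it is the product of the parities of the occupied Kramers pairs at the eight momenta $q\in\{0,\pi\}^3$ \cite{FK}. Here $\kappa_3$ is an inversion symmetry, and at these momenta $D=M\kappa_3$. The parity for $P_1$ is $-{\rm sign}\,M$, which is $+1$ at $q=0$ and $-1$ at the other seven points. Thus the invariant is $-1$ for $P_1$ and $+1$ for $P_0$. By (K3), $z\neq0$.

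Second, let $\epsilon_\mu$ be the homomorphism which sets $T_\mu=-1$. Then $\epsilon_\mu(M)\geq1$. We can scale the terms $S_\nu R_\nu\kappa_1$ in $\epsilon_\mu(D)$ to zero while its square stays at least $1$, and this deforms $\epsilon_\mu(P_1)$ to $P_0$. Hence $(\epsilon_\mu)_*z=0$ for $\mu=1,2,3$.

Now $\epsilon_3$ is a left inverse of the inclusion $\cC_2\ra\cC_3$. By (K2), $\delta$ is therefore injective on the kernel of $(\epsilon_3)_*$, and $\delta z\neq0$. By naturality $\delta z$ is annihilated by $(\epsilon_1)_*$ and $(\epsilon_2)_*$. The same argument then gives $\delta^2z\neq0$ and $\delta^3z\neq0$. By (K1) we conclude that $\ker(O_0+1)$ has odd dimension.

It remains to show that $\beta=\alpha_{O_0}$ is fermionic. We check in the Appendix that $O_0-1$ is of trace class. By the spectral theorem, $O_0$ is then the product of the reflection $e\mapsto-e$ of a single unit vector and of rotations in mutually orthogonal planes perpendicular to $e$, whose angles satisfy $\sum_m|\varphi_m|<\infty$. Let $e_m,e_m'$ be suitably oriented orthonormal bases of these planes. The rotations are implemented by the even unitary
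$$
v=\exp\Bigl(\tfrac12\sum_m\varphi_m\,c(e_m)c(e_m')\Bigr)\in\SA,
$$
where the sum converges in norm. The reflection is implemented by $\Ad_{c(e)}\circ\Theta$. Hence $\beta=\Ad_{v\,c(e)}\circ\Theta$, and $v\,c(e)$ is odd.

\section{Gapped states and the anomaly}

In this section we prove that {\it an action with the Witten anomaly does not preserve any gapped ground state, and no Hamiltonian commuting with it has a gapped ground state.} The action need not be quadratic. Together with Sections 4 and 5.3, this gives statement (2).

Let $\psi$ be a gapped ground state of $H\in\fD$, with gap $\Delta$ and time evolution $\tau_t$. We first construct truncations adapted to $\psi$, following \cite{KS,AKY}. Choose a real Schwartz function $w$ whose Fourier transform $\hat w(\lambda)=\int w(t)e^{it\lambda}dt$ satisfies $\hat w(0)=1$ and vanishes for $|\lambda|\geq\Delta$. The function $W(t)=\int_{-\infty}^tw(r)\,dr-{\bf 1}_{t>0}$ is bounded and decays faster than any power. Define
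$$
\cJ(F)=\int w(t)\,{}^{\tau_t}\!F\,dt,\qquad \cI(F)=\int W(t)\,{}^{\tau_t}\!F\,dt .
$$
By (D) these are continuous linear maps from each $\fD(U)$ to itself. We have $\cJ(H)=H$. Since $\partial_t({}^{\tau_t}\!F)=[H,{}^{\tau_t}\!F]$, integration by parts gives
\begin{equation}\label{eq:JI}
F=\cJ(F)+[H,\cI(F)].
\end{equation}

The derivation $\cJ(F)$ preserves $\psi$ for every $F\in\fD$. Indeed, by (D) we can exchange the integral with the sum over bricks and write
$$
\cJ(F)(a)=\sum_Y[f_Y,a],\qquad f_Y=\int w(t)\,\tau_t(F^Y)\,dt .
$$
In the GNS representation $f_Y\Omega=\hat w(\hat H)F^Y\Omega=\psi(F^Y)\Omega$. Since $f_Y$ is anti-Hermitian, it follows that $\psi([f_Y,a])=0$. We also note that $\cI(F)$ preserves $\psi$ whenever $F$ does, because $\tau_t$ preserves $\psi$.

For $F\in\fD(Z_k)$ let
\begin{equation}\label{eq:sigmapsi}
\sigma_k^\psi(F)=\cJ(\sigma_kF)+\bigl[\cJ(\sigma_kH),\cI(F)\bigr].
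\end{equation}
By (\ref{eq:JI}) and $\cJ(H)=H$ we have
$$
F-\sigma_k^\psi(F)=\cJ(F-\sigma_kF)+\bigl[\cJ(H-\sigma_kH),\cI(F)\bigr].
$$
By (\ref{eq:standard}), $\cJ(\sigma_kH)\in\fD(\Pi_k^+)$ and $\cJ(H-\sigma_kH)\in\fD(\Pi_k^-)$. Using (A), we see that the two expressions are continuous maps to $\fD(Z_k^+)$ and $\fD(Z_k^-)$, respectively. Thus $\sigma_k^\psi$ is a truncation. If $F$ preserves $\psi$, then so do the first term of (\ref{eq:sigmapsi}) and both entries of the commutator. Hence $\sigma_k^\psi(F)$ preserves $\psi$.

Now suppose that $\rho$ has the Witten anomaly and preserves $\psi$, and compute (\ref{eq:anomaly}) with the truncations $\sigma_k^\psi$. If a sphere $\alpha$ preserves $\psi$, then so do $\theta_t$, its truncation $\theta_t^+$, the flow $\alpha^+$, and therefore $\partial\alpha$. Applying this three times, we get $\psi\circ\beta=\psi$. On the other hand, by Section 4 the automorphism $\beta$ is fermionic for every choice of truncations, so $\beta=\Ad_u\circ\Theta$ with $u$ odd. Since $\psi$ is even, $\psi\circ\Ad_u=\psi$. Since $\psi$ is pure, $u\Omega$ is then proportional to $\Omega$, and $|\psi(u)|=1$. But an even state vanishes on odd observables. This contradiction proves the first assertion.

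For the second assertion, suppose that $H$ commutes with $\rho$ and has a gapped ground state $\psi$. Every generator $Q$ of $\rho$ commutes with $\tau_t$, so $Q=\cJ(Q)$ preserves $\psi$. This is Goldstone's theorem. As $G$ is connected, $\rho$ preserves $\psi$, which we have just shown to be impossible.

We note two consequences. First, let $H$ commute with $\rho$, and consider even finite-volume Hamiltonians whose derivations converge to $H$ on local observables. Whatever the boundary conditions, they cannot have non-degenerate ground states with a uniform gap, since a weak-$*$ limit point of these states would satisfy (\ref{eq:gap}).

Second, $\rho$ cannot be made on-site by adding on-site ancillas and conjugating with a locally generated automorphism. An on-site action stacked with its complex conjugate preserves a product state. Undoing the conjugation would give an invariant gapped state for an action which still has the Witten anomaly.

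\section{Discussion}

We have shown that Witten's anomaly, unlike the perturbative anomalies covered by the no-go theorems, can be carried by an exact action of a compact group on a lattice with finite-dimensional sites. We have also shown that it has the consequence predicted by field theory, with no assumption about the nature of a possible gapped phase. The localization procedure of \cite{KX} is stronger for spheres in a Lie group than for discrete groups, because it never requires removing a defect which is not connected to the vacuum. The proof excludes a gap, but it does not say which gapless phase a given Hamiltonian realizes.

Our charges have exponential tails, as do Ginsparg--Wilson symmetries. The construction (\ref{eq:U}) cannot avoid them, since a translation-invariant projection of finite range has a trivial strong invariant in three dimensions \cite{Read}. We do not know whether an interacting action of strictly finite range can have the Witten anomaly. If it can, Section 6 applies to it.

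We have also not proved a converse beyond statement (3). For a representation of even index, such as isospin $3/2$, the obstruction studied here vanishes. It would be interesting to know whether $\rho_\pi$ then preserves some interacting gapped state.

\appendix

\section{Single-particle computations}

The four matrices $R_1\kappa_1$, $R_2\kappa_1$, $R_3\kappa_1$ and $\kappa_3$ anticommute with each other. The first three are antisymmetric and square to $-1$. The operator $S_\mu$ is antisymmetric, with $S_\mu^2=-\sin^2q_\mu$ in momentum space. Hence $D$ is symmetric. Setting $r_\mu=1-\cos q_\mu\geq0$, we find
$$
D^2=\sum_\mu(2r_\mu-r_\mu^2)+(r_1+r_2+r_3-1)^2=1+2\sum_{\mu<\nu}r_\mu r_\nu\geq1 .
$$

The antisymmetric matrix $R_3\kappa_3$ commutes with $R_1\kappa_1$, $R_2\kappa_1$ and $\kappa_3$, and anticommutes with $R_3\kappa_1$. Thus it commutes with $D_\perp$, and $B=R_3\kappa_3D_\perp$ is antisymmetric. Both factors of $B$ commute with $D_\perp$ and anticommute with $S_3R_3\kappa_1$, so $B$ commutes with $D$. It commutes with $Sp(n)$ because it involves only right multiplications. Finally, $B^2=-D_\perp^2=-E^2$, with $E$ as in (\ref{eq:E}).

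After complexification $\HH^n$ becomes $\CC^{2n}\otimes\CC^2$, where $Sp(n)$ acts on the first factor and the $R_\mu$ act on the second. Thus $D(q)$ and $B(q)$ act on $\CC^2\otimes\CC^2$, where $P(q)$ has rank two. Each of $B$ and
$$
BD=E^2R_3\kappa_3+S_3\,R_3\kappa_3D_\perp R_3\kappa_1
$$
is a sum of terms containing a traceless matrix in at least one of the two factors. Hence $\tr(BP)=0$, and the eigenvalues of $iB(q)$ on the range of $P(q)$ are $+E(q)$ and $-E(q)$.

Let us show that $O_0-1$ is of trace class. For $m>3$ the matrices with $\sup_{x,y}(1+|x-y|)^m\|K_{xy}\|<\infty$ form a Banach algebra, so the flow of a continuous path in $\fB(\RR^3)$ stays in $\fB(\RR^3)$. By the triangle inequality each $\fB(U)$ is a two-sided ideal in $\fB(\RR^3)$, with continuous multiplication. Consider the last step (\ref{eq:lift}), where $k=1$. By Section 3, $K(t)$ is a smooth path in $\fB(Z_1)$. Therefore $K^+=\chi_1K\chi_1$ and $K^-=K-K^+$ are smooth paths in $\fB(Z_1^+)$ and $\fB(Z_1^-)$. We have
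$$
O^+(1)-1=\int_0^1O^+K^+\,dt,\qquad O^+(1)O_1(1)^{-1}-1=-\int_0^1O^+K^-O_1^{-1}\,dt .
$$
Since $O_1(1)=1$, both left-hand sides equal $O_0-1$. Thus
$$
O_0-1\in\fB(Z_1^+)\cap\fB(Z_1^-)=\fB(\{0\}).
$$
Its matrix elements are absolutely summable, so it is of trace class.

\end{document}
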